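\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
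\newcommand{\ra}{\rangle}

\begin{document}

\title{The Hilbert Transform with Two Matrix Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ and $V$ be $d\times d$ matrix measures on the real line without common point masses. We prove that the Hilbert transform is bounded from $L^2(W)$ to $L^2(V)$ if and only if the Poisson $A_2$ constant $\cA$ and the two interval testing constants $\cT,\cT^*$ are finite. More precisely, its norm $\cN$ satisfies
\[ \max\{\cA,\cT,\cT^*\}\le \cN\lesssim d\,(\cT+\cT^*)+d^2\cA. \]
This establishes the matrix version of the Nazarov-Treil-Volberg conjecture. The proof uses a square function adapted to each measure and a matrix Carleson embedding. As applications, we characterize the two weight boundedness of commutators for arbitrary measures, and the solvability of self-adjoint Sylvester equations with finite rank data.
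\end{abstract}

\maketitle

\section{Introduction}

\subsection{Scalar Setting}
Let $\sigma$ and $\omega$ be locally finite positive measures on $\R$, and consider the Hilbert transform
\[ H^\sigma f(x)\equiv\int_\R\frac{f(t)}{x-t}\,d\sigma(t), \]
interpreted through its truncations. If $d\omega=w\,dx$ and $d\sigma=w^{-1}dx$, then $H^\sigma$ maps $L^2(\sigma)$ to $L^2(\omega)$ exactly when $w$ is an $A_2$ weight. The two weight problem removes the link between the measures:
\begin{center}
For which pairs $(\sigma,\omega)$ is $H^\sigma$ bounded from $L^2(\sigma)$ to $L^2(\omega)$?
\end{center}
Cotlar-Sadosky gave a complex-analytic answer in \cite{cs79}, but a real-variable answer took much longer. A Poisson version of the $A_2$ condition is necessary, and Nazarov showed that it is not sufficient; see \cite{nv02}. Nazarov-Treil-Volberg conjectured that it becomes sufficient if the operator and its adjoint are also tested on indicators of intervals, and they proved this under side conditions \cite{vol03}. For measures without common point masses, the conjecture was settled by Lacey-Sawyer-Shen-Uriarte-Tuero \cite{lssu14} and Lacey \cite{l14}. Hyt\"onen treated common point masses in \cite{h18}.

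\subsection{Vector Setting}
A \emph{matrix measure} $W$ is a countably additive function on the bounded Borel subsets of $\R$ whose values are positive semidefinite $d\times d$ matrices. The space $L^2(W)$ consists of the $\Cc^d$-valued Borel functions with
\[ \|f\|_W^2\equiv\int_\R\la dW(t)f(t),f(t)\ra<\infty, \]
modulo functions of norm zero. For compactly supported $f\in L^2(W)$, set
\[ H^W_\eps f(x)\equiv\int_{|x-t|>\eps}\frac{dW(t)f(t)}{x-t}. \]
Given a second matrix measure $V$, we want to estimate
\[ \cN\equiv\sup_{\eps>0}\|H_\eps^W\|_{L^2(W)\to L^2(V)}. \]

The one weight case, where $W$ and $V$ have mutually inverse densities, is well understood. In \cite{tv97}, Treil-Volberg characterized boundedness by the matrix $A_2$ condition. Bickel-Petermichl-Wick \cite{bpw16}, building on Petermichl-Pott \cite{pp02}, bounded the norm by the power $\frac32$ of the $A_2$ characteristic times a logarithm, and Nazarov-Petermichl-Treil-Volberg removed the logarithm in \cite{nptv17}. Domelevo-Petermichl-Treil-Volberg showed that $\frac32$ is optimal \cite{dptv24}; see \cite{dkptv26} for the Poisson characteristic.

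Much less is known for two weights. The results of Kerr \cite{k09} and Bickel-Wick \cite{bw16}, and the two weight estimates in \cite{nptv17}, impose Muckenhoupt-type conditions on the individual weights. Cruz-Uribe-Isralowitz-Moen found sufficient bump conditions in \cite{cim18}. For general matrix measures, Liaw-Treil proved the necessity of the Poisson $A_2$ condition in their work on finite rank perturbations \cite{lt20}. The result closest to ours is due to Bickel-Culiuc-Treil-Wick \cite{bctw19}. Using the embedding theorem of Culiuc-Treil \cite{ct19}, they characterized the boundedness of well localized dyadic operators between arbitrary matrix measures. The Hilbert transform is an average of such operators, but testing conditions for an average do not pass to its individual terms.

\subsection{Matrix Two Weight Problem}
This leaves the following question, which to our knowledge has been open for every $d\ge2$:
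\begin{center}
Does the Nazarov-Treil-Volberg conjecture hold for matrix measures?
\end{center}
To make it precise, write $P_z(t)\equiv\im z/|t-z|^2$ for $z$ in the upper half-plane $\Cc_+$, and define
\[ \bW(z)\equiv\int P_z\,dW,\qquad \bV(z)\equiv\int P_z\,dV,\qquad
\cA\equiv\sup_{z\in\Cc_+}\big\|\bV(z)^{\frac12}\bW(z)^{\frac12}\big\|. \]
The last norm increases with each of the two matrices. If the integrals diverge, we define $\cA$ by restricting both measures to a bounded interval and taking the supremum over intervals. Let $\cT$ and $\cT^*$ be the best constants in
\[ \|\one_IH^W_\eps(\one_Ie)\|_V\le\cT\|\one_Ie\|_W,\qquad
\|\one_IH^V_\eps(\one_Ie)\|_W\le\cT^*\|\one_Ie\|_V, \]
where $I$ ranges over all bounded intervals, $e\in\Cc^d$, and $\eps>0$. Our main result answers the question.

\begin{theorem}\label{thm:main}
Let $W$ and $V$ be $d\times d$ matrix measures such that
\begin{equation}\label{eqn:atoms}
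V(\{x\})W(\{x\})=0\qquad\forall x\in\R.
\end{equation}
Then, with an absolute implied constant,
\[ \max\{\cA,\cT,\cT^*\}\le\cN\lesssim d\,(\cT+\cT^*)+d^2\cA. \]
\end{theorem}

No doubling, absolute continuity or invertibility is assumed. Condition \eqref{eqn:atoms} holds if there are no common point masses, and for $d=1$ it is the hypothesis of \cite{lssu14,l14}.

The proofs in \cite{lssu14,l14} rest on stopping times, maximal functions, and energy estimates that exploit positivity. These tools are poorly suited to matrix measures; for instance, a natural weighted maximal function is unbounded \cite{npst22}. We use instead the strategy of Bickel-Petermichl-Wick \cite{bpw16}. They pass to a square function with the averages of the weight placed inside, split each Haar coefficient into a part adapted to the weight and a remainder, and estimate the remainder with a matrix Carleson embedding. With Poisson averages in place of dyadic ones, their splitting reads
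\begin{equation}\label{eqn:split}
\partial F=\bW\,\partial a+(\partial\bW)a,\qquad\text{where } F(z)=\int P_z\,dWf\ \text{ and }\ a=\bW^{-1}F.
\end{equation}
The first term satisfies a square function estimate for every $W$. The second does not, even when $W$ is a point mass. Our main observation is that in the bilinear form of the Hilbert transform, the remainders coming from $W$ and $V$ can be exchanged, by an exact identity, for two paraproducts. The Carleson conditions for these paraproducts follow from testing on the kernels $1/(t-z)$.

\subsection{Outline of Paper}
Section \ref{sec:basic} fixes notation and collects elementary tools. In Section \ref{sec:square}, we prove the square function estimate and a Poisson version of the Culiuc-Treil embedding theorem.

Section \ref{sec:kernel} contains the identity just mentioned, Lemma \ref{lem:identity}. It yields Theorem \ref{thm:kernel}, which says that it suffices to test the operator and its adjoint on reproducing kernels. In Section \ref{sec:ht}, we pass from intervals to kernels with a matrix Hardy inequality and prove Theorem \ref{thm:main}. The scalar theorem is not used at any point.

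Section \ref{sec:app} gives the applications to commutators and Sylvester equations. In Section \ref{sec:open}, we show that some dependence on $d$ is unavoidable and list the questions that remain.

\section{Basic Facts and Notation}\label{sec:basic}

All constants implied by $\lesssim$ and $\approx$ are absolute; in particular, they do not depend on $d$. Inner products are linear in the first variable, and $|e|_A^2\equiv\la Ae,e\ra$ for a matrix $A\ge0$. Until Remark \ref{rem:compact}, \emph{we assume that $W$ and $V$ have compact support}. Then $\cS\equiv C^\infty(\R,\Cc^d)$ is dense in both $L^2(W)$ and $L^2(V)$. Vectors $e\in\Cc^d$ are identified with constant functions.

\subsection{Bounded Kernels}
By the operator with scalar kernel $K$, we mean the map $f\mapsto\int K(\cdot,t)\,dW(t)f(t)$ from $L^2(W)$ to $L^2(V)$.

\begin{lemma}\label{lem:block}
Let $I$ be a bounded interval. If $K$ vanishes off $I\times I$ and $|K|\le\lambda/|I|$, then the operator with kernel $K$ has norm at most $\sqrt d\,\lambda\cA$.
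\end{lemma}

\begin{proof}
Write $dW=W'dw$ and $dV=V'dv$, where $w=\Tr W$ and $v=\Tr V$. We have
\[ |\la W'(t)f(t),V'(x)g(x)\ra|\le\big(\Tr V'(x)W'(t)\big)^{\frac12}\,|f(t)|_{W'(t)}\,|g(x)|_{V'(x)}. \]
By Cauchy-Schwarz, the norm is at most $\lambda|I|^{-1}(\Tr V(I)W(I))^{1/2}$. If $z$ lies at height $|I|/2$ above the center of $I$, then $P_z\ge|I|^{-1}$ on $I$. Hence $\Tr V(I)W(I)\le|I|^2\Tr\bV(z)\bW(z)\le d|I|^2\cA^2$.
\end{proof}

We will combine this with a standard fact. If the sets $E_m$ partition $\R$, then
\begin{equation}\label{eqn:schur}
\|\one_{E_m}T\one_{E_l}\|\le c_{m-l}\quad\forall m,l\qquad\Longrightarrow\qquad\|T\|\le\sum_nc_n.
\end{equation}

\subsection{Poisson Averages}
For nonreal $z$, let $k_z(t)\equiv1/(t-z)$ and
\[ C_Wf(z)\equiv\int k_z\,dWf,\qquad\bC_W(z)\equiv\int k_z\,dW. \]
For $z\in\Cc_+$, we always write $y=\im z$, so that $P_z=y|k_z|^2=(k_z-k_{\bar z})/2i$. The function $F(z)=\int P_z\,dWf$ is harmonic, and on $\Cc_+$,
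\begin{equation}\label{eqn:cauchy}
C_Wf(z)-C_Wf(\bar z)=2iF(z),\qquad\partial C_Wf=2i\,\partial F,\qquad\bar\partial C_Wf=0.
\end{equation}
Taking $f$ constant gives the same relations between $\bC_W$ and $\bW$. Define the localized inner product
\[ \la f,g\ra_{W,z}\equiv\int P_z\la dWf,g\ra=y\la k_zf,k_zg\ra_W=y\la k_{\bar z}f,k_{\bar z}g\ra_W, \]
which is harmonic in $z$. Note that $\|e\|_{W,z}=|e|_{\bW(z)}$.

Since $P_z$ is bounded above and below on the support of $W$, the range of $\bW(z)$ does not depend on $z$, and it contains $F(z)$. Inverses of $\bW(z)$ are taken on this fixed subspace. The \emph{weighted average} of $f\in L^2(W)$ is the smooth function
\[ \la f\ra^W_z\equiv\bW(z)^{-1}F(z). \]
If $a=\la f\ra_z^W$, then $f-a$ is orthogonal to the constants in $\la\cdot,\cdot\ra_{W,z}$. Therefore
\begin{equation}\label{eqn:osc}
E^W_f(z)\equiv\|f-a\|^2_{W,z}=\|f\|_{W,z}^2-|a|^2_{\bW(z)}=\min_{c\in\Cc^d}\|f-c\|^2_{W,z}.
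\end{equation}

\subsection{Green's Formula}
Put $\Delta\equiv\partial\bar\partial$. Sums $\sum_D$ run over $D\in\{\partial,\bar\partial\}$. For smooth vector functions $p$ and $q$,
\[ \Delta\la p,q\ra=\la\Delta p,q\ra+\la p,\Delta q\ra+\sum_D\la Dp,Dq\ra. \]
Suppose that $U$ is a smooth Hermitian matrix function and that $Uq$ is harmonic. Then $(\Delta U)q+U\Delta q+\sum_D(DU)^*Dq=0$. Pairing with any vector $p$ gives
\begin{equation}\label{eqn:harm1}
\la Up,\Delta q\ra+\sum_D\la(DU)p,Dq\ra=-\la(\Delta U)p,q\ra.
\end{equation}
Combining the case $p=q$ with the product rule, we obtain
\begin{equation}\label{eqn:harm2}
\Delta\la Uq,q\ra=\sum_D\la UDq,Dq\ra-\la(\Delta U)q,q\ra.
\end{equation}

For $0<r<1$, let $m_r(u)$ be the mean of $u\big(i\frac{1+\zeta}{1-\zeta}\big)$ over the circle $|\zeta|=r$. Let $\nu_r$ be the measure on $\Cc_+$ with density $\frac2\pi\log^+\big(r|z+i|/|z-i|\big)$ with respect to area. Green's formula on the disk and conformal invariance give
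\begin{equation}\label{eqn:green}
m_r(u)-u(i)=\int\Delta u\,d\nu_r\qquad\forall u\in C^2(\Cc_+).
\end{equation}
In particular, $m_r(\|f\|^2_{W,z})=\|f\|^2_{W,i}$. The use of harmonic extensions and Green's formula in weighted estimates for the Hilbert transform goes back to \cite{tv97b,tvz97,pw02}.

\subsection{Removing a Parameter}
The next lemma isolates the final step in Culiuc-Treil's proof of their embedding theorem \cite{ct19}. They attribute the use of a parameter to Nazarov, and it first appeared in \cite{nptv02}. We finish the argument with Markov's inequality.

\begin{lemma}\label{lem:param}
Let $(\Omega,\mu)$ be a measure space. Let $K_\xi$ be operators of rank at most $d$ on a separable Hilbert space with $0\le K_\xi\le\kappa^2$, let $\Gamma_\xi$ be bounded operators from that space to $\Cc^d$, and let $h_\xi$ be vectors, all depending measurably on $\xi\in\Omega$. If
\[ s\int|\Gamma_\xi(1+sK_\xi)^{-1}h_\xi|^2\,d\mu(\xi)\le B\qquad\forall s>0, \]
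then $\int|\Gamma_\xi h_\xi|^2\,d\mu(\xi)\le4d^2\kappa^2B$.
\end{lemma}

\begin{proof}
By scaling, we may assume $\kappa=B=1$. For $s>0$, the expression
\[ p_\xi(s)\equiv\det(1+sK_\xi)^2\,|\Gamma_\xi(1+sK_\xi)^{-1}h_\xi|^2 \]
is a polynomial of degree at most $2d$, and $\det(1+sK_\xi)\le(1+s)^d$. Each value $p_\xi(s)$ with $s>0$ is integrable in $\xi$, so by interpolation the coefficients are too. Thus $p\equiv\int p_\xi\,d\mu$ is a polynomial with $0\le sp(s)\le(1+s)^{2d}$ for $s>0$. In particular, its degree is at most $2d-1$. It follows that
\[ q(u)\equiv u(1-u)^{2d-1}p\Big(\frac u{1-u}\Big) \]
is a polynomial of degree at most $2d$ with $0\le q\le1$ on $[0,1]$. Markov's inequality states that a polynomial of degree $n$ bounded by $1$ on $[0,1]$ has derivative bounded by $2n^2$ there. Applying it to $2q-1$ gives $p(0)=q'(0)\le4d^2$.
\end{proof}

\section{Square Function Estimates}\label{sec:square}

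\subsection{Adapted Square Function}
The derivatives of $\la f\ra_z^W$ play the role of the disbalanced Haar coefficients in \cite{tv97,bpw16}. They obey the following form of Parseval's identity.

\begin{theorem}\label{thm:square}
Let $f\in L^2(W)$ and $a(z)=\la f\ra_z^W$. Then $-\Delta E_f^W=\sum_D|Da|_\bW^2$, and
\begin{equation}\label{eqn:square}
|a(i)|^2_{\bW(i)}+\int\sum_D|Da|^2_{\bW}\,d\nu_r=\|f\|^2_{W,i}-m_r(E_f^W)\le\|f\|^2_{W,i}.
\end{equation}
If $f\in\cS$, then $m_r(E_f^W)\to0$ as $r\to1$.
\end{theorem}

\begin{proof}
The functions $\bW$, $\bW a$ and $\|f\|_{W,z}^2$ are harmonic. So the first claim follows from \eqref{eqn:osc} and \eqref{eqn:harm2}, and \eqref{eqn:square} follows from \eqref{eqn:green}.

Now let $f\in\cS$. Changing $f$ off the support of $W$, we may assume that it is bounded and has a Lipschitz constant $L$. Put $w=\Tr W$. The choices $c=f(\re z)$ and $c=0$ in \eqref{eqn:osc} give
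\[ E_f^W(z)\le L^2w(\R)\,y\qquad\text{and}\qquad E_f^W(z)\le\|f\|_\infty^2\int P_z\,dw. \]
The first bound tends to zero with $y$, and the second as $|z|\to\infty$. Hence $E_f^W$ is uniformly small outside large compact subsets of $\Cc_+$, and $m_r(E_f^W)\to0$.
\end{proof}

\subsection{Carleson Embedding Theorem}
Here is the Poisson analogue of the main result of \cite{ct19}. We use the same Bellman function.

\begin{theorem}\label{thm:cet}
Let $M$ be a smooth Hermitian matrix function on $\Cc_+$ with $0\le M\le\kappa^2\bW$ and $\Delta M\le0$. Let $f\in L^2(W)$ and $a(z)=\la f\ra_z^W$. Then
\[ \int\la(-\Delta M)a,a\ra\,d\nu_r\le4d^2\kappa^2\|f\|_{W,i}^2\qquad\forall r\in(0,1). \]
\end{theorem}

\begin{proof}
Since $M$ vanishes on the kernel of $\bW$, we can work on the range of $\bW$. Fix $s>0$ and put $F=\bW a$, $U=\bW+sM$, and $a_s=U^{-1}F$. Inverting the inequality $\bW\le U$ gives
\[ 0\le\la Ua_s,a_s\ra=\la U^{-1}F,F\ra\le\la\bW^{-1}F,F\ra\le\|f\|^2_{W,z}. \]
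As $Ua_s=F$ is harmonic, \eqref{eqn:harm2} gives $\Delta\la Ua_s,a_s\ra\ge s\la(-\Delta M)a_s,a_s\ra$. So by \eqref{eqn:green},
\[ s\int\la(-\Delta M)a_s,a_s\ra\,d\nu_r\le\|f\|_{W,i}^2. \]
Now apply Lemma \ref{lem:param} with $K=\bW^{-\frac12}M\bW^{-\frac12}$, $\Gamma=(-\Delta M)^{\frac12}\bW^{-\frac12}$, and $h=\bW^{-\frac12}F$.
\end{proof}

\section{Testing on Reproducing Kernels}\label{sec:kernel}

Only two algebraic properties of the Hilbert transform matter in this section. We call linear maps $X:\cS\to L^2(V)$ and $Y:\cS\to L^2(W)$ a \emph{Hilbert pair} if, for all $f,g\in\cS$,
\begin{align}
\la Xf,g\ra_V&=-\la f,Yg\ra_W,\label{eqn:anti}\\
x\,Xf-X(tf)&=\int dWf\quad\text{in }L^2(V).\label{eqn:comm}
\end{align}
Here $x$ and $t$ denote multiplication by the independent variable. By duality, $Y$ satisfies \eqref{eqn:comm} with $W$ and $V$ interchanged, so the definition is symmetric. Let $\cR$ and $\cR^*$ be the best constants in
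\[ \|X(k_ze)\|_V\le\cR\|k_ze\|_W,\qquad\|Y(k_ze)\|_W\le\cR^*\|k_ze\|_V, \]
where $z\in\Cc\setminus\R$ and $e\in\Cc^d$.

\begin{theorem}\label{thm:kernel}
Let $(X,Y)$ be a Hilbert pair with $\cR,\cR^*<\infty$. Then
\[ \|Xf\|_V\le(2d+1)(\cR+\cR^*)\|f\|_W\qquad\forall f\in\cS. \]
\end{theorem}

For unweighted Hankel operators, the corresponding result is Bonsall's theorem \cite{b84}, which Treil proved with Green's formula in \cite{t15}. In the two weight setting, the example of Nazarov-Volberg \cite{nv02} shows that testing on one side is not enough.

\subsection{Localized Forms}
Replacing $f$ by $k_zf$ in \eqref{eqn:comm} and using $tk_z=1+zk_z$, we find that for nonreal $z$,
\begin{equation}\label{eqn:resolvent}
X(k_zf)=k_z\big(Xf+C_Wf(z)\big),\qquad Y(k_zg)=k_z\big(Yg+C_Vg(z)\big).
\end{equation}
For $z\in\Cc_+$, define $Q_z(f,g)\equiv y\la X(k_zf),k_zg\ra_V$. By \eqref{eqn:anti} and \eqref{eqn:resolvent},
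\begin{equation}\label{eqn:Q}
Q_z(f,g)=\la Xf+C_Wf(z),g\ra_{V,z}=-\la f,Yg+C_Vg(z)\ra_{W,z}.
\end{equation}
Define smooth matrix functions $\alpha$, $\beta$, $\bQ$ and $\widetilde\bQ$ on $\Cc_+$ by
\[ \alpha(z)e\equiv\la Ye\ra^W_z,\quad\beta(z)e\equiv\la Xe\ra_z^V,\quad\la\bQ(z)e,e'\ra\equiv Q_z(e,e'),\quad\widetilde\bQ\equiv\bQ-2i\bV\bW. \]
Applied to constants, \eqref{eqn:Q} gives two factorizations:
\begin{equation}\label{eqn:factor}
\bQ=\bV(\beta+\bC_W),\qquad\bQ^*=-\bW(\alpha+\bC_V).
\end{equation}
By \eqref{eqn:cauchy}, $\widetilde\bQ(z)=\bV(z)(\beta(z)+\bC_W(\bar z))$. So \eqref{eqn:resolvent} at the point $\bar z$ shows that $\la\widetilde\bQ(z)e,e'\ra=y\la X(k_{\bar z}e),k_{\bar z}e'\ra_V$. The definition of $\cR$ now yields
\begin{equation}\label{eqn:Qbound}
|\la\bQ e,e'\ra|\le\cR|e|_\bW|e'|_\bV,\qquad|\la\widetilde\bQ e,e'\ra|\le\cR|e|_\bW|e'|_\bV.
\end{equation}
Subtracting, we get $|\la\bV\bW e,e'\ra|\le\cR|e|_\bW|e'|_\bV$. In other words,
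\begin{equation}\label{eqn:AR}
\cA\le\cR.
\end{equation}
This recovers the necessity of the $A_2$ condition, known from \cite{lt20}.

The following identity is the heart of the paper. Its point is that no derivative of $\bW$ or $\bV$ appears as a factor on the right side.

\begin{lemma}\label{lem:identity}
Let $f,g\in\cS$, $a(z)=\la f\ra_z^W$, $b(z)=\la g\ra_z^V$, and
\[ \Theta(z)\equiv Q_z(f,g)-\la\bQ(z)a(z),b(z)\ra. \]
Then
\begin{equation}\label{eqn:identity}
-\Delta\Theta=\la\widetilde\bQ\,\partial a,\partial b\ra+\la\bQ\,\bar\partial a,\bar\partial b\ra+\sum_D\la\bV(D\beta)a,Db\ra-\sum_D\la Da,\bW(D\alpha)b\ra.
\end{equation}
\end{lemma}

\begin{proof}
Let $F=\bW a$ and $G=\bV b$, which are harmonic. By \eqref{eqn:Q}, $Q_z(f,g)$ is the sum of the harmonic function $\la Xf,g\ra_{V,z}$ and $\la C_Wf(z),G(z)\ra$. So by \eqref{eqn:cauchy} and \eqref{eqn:split},
\begin{equation}\label{eqn:lapQ}
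\Delta Q_z(f,g)=2i\la\partial F,\partial G\ra=2i\big\la\bW\partial a+(\partial\bW)a,\ \bV\partial b+(\partial\bV)b\big\ra.
\end{equation}
Next, the product rule gives $\Delta\la\bQ a,b\ra=S_0+S_1+S_2+S_3$, where
\[ \begin{aligned}
S_0&=\sum_D\la\bQ Da,Db\ra,&\qquad S_1&=\la\bQ a,\Delta b\ra+\sum_D\la(D\bQ)a,Db\ra,\\
S_3&=\la(\Delta\bQ)a,b\ra,& S_2&=\la\Delta a,\bQ^*b\ra+\sum_D\la Da,D(\bQ^*)b\ra.
\end{aligned} \]
Write $\bQ=\bV\gamma$ with $\gamma=\beta+\bC_W$, so that $D\bQ=(D\bV)\gamma+\bV D\gamma$. By \eqref{eqn:harm1} with $U=\bV$, $q=b$ and $p=\gamma a$, the terms of $S_1$ that do not contain $D\gamma$ cancel. Using \eqref{eqn:cauchy} for the derivatives of $\bC_W$, we obtain
\[ S_1=\sum_D\la\bV(D\gamma)a,Db\ra=\sum_D\la\bV(D\beta)a,Db\ra+2i\la(\partial\bW)a,\bV\partial b\ra. \]
The same argument with the second factorization in \eqref{eqn:factor} gives
\[ S_2=-\sum_D\la Da,\bW(D\alpha+D\bC_V)b\ra=-\sum_D\la Da,\bW(D\alpha)b\ra+2i\la\bW\partial a,(\partial\bV)b\ra. \]
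Finally, the first equality in \eqref{eqn:lapQ}, applied to constant functions, shows that
\[ S_3=2i\la(\partial\bW)a,(\partial\bV)b\ra. \]
Thus three of the four terms in \eqref{eqn:lapQ} occur in $S_1+S_2+S_3$, and they cancel in $-\Delta\Theta$. What is left of \eqref{eqn:lapQ} contributes $-2i\la\bV\bW\partial a,\partial b\ra$, which together with $S_0$ gives the first two terms of \eqref{eqn:identity}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kernel}}
Keep the notation of Lemma \ref{lem:identity}. By \eqref{eqn:green},
\begin{equation}\label{eqn:rep}
Q_i(f,g)=m_r(\Theta)+\la\bQ(i)a(i),b(i)\ra+\int(-\Delta\Theta)\,d\nu_r.
\end{equation}

We first show that $m_r(\Theta)\to0$ as $r\to1$. Fix $z$ and regard $a=a(z)$ and $b=b(z)$ as constant functions. Then $\Theta(z)=Q_z(f,g-b)+Q_z(f-a,b)$. Since $g-b$ is orthogonal to the constants, \eqref{eqn:Q} shows that the first term is $\la Xf,g-b\ra_{V,z}$. The second is $-y\la k_z(f-a),Y(k_zb)\ra_W$. Therefore
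\[ |\Theta(z)|\le\|Xf\|_{V,z}\,E_g^V(z)^{\frac12}+\cR^*E_f^W(z)^{\frac12}\,\|g\|_{V,z}. \]
By Cauchy-Schwarz and Theorem \ref{thm:square},
\[ m_r(|\Theta|)\le\|Xf\|_{V,i}\,m_r(E_g^V)^{\frac12}+\cR^*m_r(E^W_f)^{\frac12}\,\|g\|_{V,i}\to0. \]

Now insert \eqref{eqn:identity} into \eqref{eqn:rep}. By \eqref{eqn:Qbound} and \eqref{eqn:square}, the terms containing $\bQ$ or $\widetilde\bQ$ contribute at most
\[ \cR\Big(|a(i)|_{\bW(i)}|b(i)|_{\bV(i)}+\int\sum_D|Da|_\bW|Db|_\bV\,d\nu_r\Big)\le\cR\|f\|_{W,i}\|g\|_{V,i}. \]

It remains to bound the two paraproducts. Define a Hermitian matrix function $M$ by $\la M(z)e,e\ra\equiv E^V_{Xe}(z)$. Theorem \ref{thm:square}, applied to $Xe\in L^2(V)$, gives
\[ \la(-\Delta M)e,e\ra=\sum_D|(D\beta)e|_\bV^2\ge0. \]
By \eqref{eqn:osc} and \eqref{eqn:resolvent},
\[ 0\le\la M(z)e,e\ra\le\|Xe+\bC_W(z)e\|^2_{V,z}=y\|X(k_ze)\|_V^2\le\cR^2|e|^2_{\bW(z)}. \]
So Theorem \ref{thm:cet} applies with $\kappa=\cR$. Together with \eqref{eqn:square} for $g$, it gives
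\[ \begin{aligned}
\int\sum_D|\la\bV(D\beta)a,Db\ra|\,d\nu_r&\le\Big(\int\la(-\Delta M)a,a\ra\,d\nu_r\Big)^{\frac12}\Big(\int\sum_D|Db|_\bV^2\,d\nu_r\Big)^{\frac12}\\
&\le2d\,\cR\|f\|_{W,i}\|g\|_{V,i}.
\end{aligned} \]
By symmetry, the term containing $\alpha$ obeys the same bound with $\cR^*$ in place of $\cR$. Letting $r\to1$ in \eqref{eqn:rep}, we conclude that
\[ |\la X(k_if),k_ig\ra_V|\le(2d+1)(\cR+\cR^*)\|k_if\|_W\|k_ig\|_V. \]
Since multiplication by $k_i$ maps $\cS$ onto $\cS$, the theorem follows. \qed

\section{The Hilbert Transform}\label{sec:ht}

\subsection{From Intervals to Kernels}
Partition $\R$ into the intervals $I_0=(-1,1)$, $I_j=[2^{j-1},2^j)$ and $I_{-j}=-I_j$ for $j\ge1$. For $m\ge0$, put $E_m\equiv I_m\cup I_{-m}$. We need a matrix version of Muckenhoupt's weighted Hardy inequality \cite{m72}.

\begin{lemma}\label{lem:hardy}
For $f\in L^2(W)$, let $L_mf\equiv\int_{|t|\ge2^m}t^{-1}dW(t)f(t)$. Then
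\[ \sum_{m\ge0}|L_mf|^2_{V(E_m)}\le16d^2\cA^2\|f\|_W^2. \]
\end{lemma}

\begin{proof}
Let $G_m=V((-2^m,2^m))$ and $K_m=L_m^*G_mL_m$. Comparing with the Poisson kernel at $2^mi$ gives
\[ G_m\le2^{m+1}\bV(2^mi),\qquad L_mL_m^*=\int_{|t|\ge2^m}\frac{dW(t)}{t^2}\le2^{1-m}\bW(2^mi). \]
Hence $0\le K_m\le4\cA^2$, and $K_m$ has rank at most $d$.

Let $\mathcal H_m$ be the subspace of functions supported in $\{|t|\ge2^m\}$, and let $f_m$ be the projection of $f$ onto it. Fix $s>0$ and define
\[ \psi_m\equiv\max_{h\in\mathcal H_m}\Big(2\re\la f,h\ra_W-\|h\|_W^2-s|L_mh|_{G_m}^2\Big)\ge0. \]
The maximum is attained at $h_m=(1+sK_m)^{-1}f_m$. For $m\ge1$, we have $\mathcal H_m\subset\mathcal H_{m-1}$, $L_{m-1}h_m=L_mh_m$, and $G_m-G_{m-1}=V(E_m)$. Using $h_m$ as a competitor for $\psi_{m-1}$, we get
\[ \psi_{m-1}\ge\psi_m+s|L_mh_m|^2_{V(E_m)}. \]
This also holds for $m=0$ if we set $\psi_{-1}=\|f\|_W^2$. Summing over $m$,
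\[ s\sum_{m\ge0}\big|V(E_m)^{\frac12}L_m(1+sK_m)^{-1}f_m\big|^2\le\|f\|^2_W, \]
and Lemma \ref{lem:param} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:kernel}
If $z$ is nonreal, $0<\eps<|\im z|$, and $e\in\Cc^d$, then
\[ \|H^W_\eps(k_ze)\|_V\lesssim(\cT+d\cA)\|k_ze\|_W. \]
\end{proposition}

\begin{proof}
For $x_0\in\R$ and $\lambda>0$, replacing $W(E)$ by $\lambda^{-1}W(x_0+\lambda E)$, and likewise for $V$, does not change $\cA$ or $\cT$. So we may assume that $z=\pm i$ and $\eps<1$.

Let $\phi=k_ze$, and let $I_j^*$ be the interval $I_{j-1}\cup I_j\cup I_{j+1}$. Then $|k_z|\approx2^{-|j|}$ on $I_j^*$. If $x\in I_j$ and $t\notin I_j^*$, then $|x-t|\ge\max\{1,2^{|j|-2}\}>\eps$. Since $k_z(t)=k_z(x)+(x-t)k_z(x)k_z(t)$, for $x\in I_j$ we have
\begin{equation}\label{eqn:localfar}
H_\eps^W\phi(x)=k_z(x)H_\eps^W(\one_{I_j^*}e)(x)+\int K(x,t)\,dW(t)\phi(t),
\end{equation}
where
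\[ K(x,t)=\begin{cases}k_z(x)\one_{\{|x-t|>\eps\}},&t\in I_j^*,\\ 1/(x-t),&t\notin I_j^*.\end{cases} \]
The intervals $I_j^*$ have bounded overlap, so the first term in \eqref{eqn:localfar} satisfies
\[ \sum_j\|\one_{I_j}k_zH_\eps^W(\one_{I_j^*}e)\|_V^2\lesssim\cT^2\sum_j4^{-|j|}\|\one_{I_j^*}e\|_W^2\lesssim\cT^2\|\phi\|_W^2. \]

We claim that the operator with kernel $K$ has norm $\lesssim d\cA$. For $x\in E_m$ and $t\in E_l$, write
\[ K(x,t)=\frac{\one_{\{l<m\}}}x-\frac{\one_{\{l>m\}}}t+K'(x,t). \]
By Lemma \ref{lem:hardy}, the second kernel on the right defines an operator of norm at most $4d\cA$. So does the first, by duality and the same lemma with $W$ and $V$ interchanged. The remainder satisfies
\[ |K'(x,t)|\lesssim2^{-|m-l|}\,2^{-\max\{m,l\}}. \]
Indeed, if $|m-l|\le1$, then $K$ and the two subtracted kernels are each $\lesssim2^{-m}$. If $l\le m-2$, then $|t|\le|x|/2$ and $K'=t/(x(x-t))$. If $l\ge m+2$, then $|x|\le|t|/2$ and $K'=x/(t(x-t))$. Now $E_m\cup E_l$ lies in an interval of length $2^{1+\max\{m,l\}}$. By Lemma \ref{lem:block}, the corresponding block of $K'$ has norm $\lesssim\sqrt d\,\cA\,2^{-|m-l|}$, and \eqref{eqn:schur} proves the claim.
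\end{proof}

\subsection{Truncations}
The next two lemmas connect the operators $H_\eps^W$ with Hilbert pairs.

\begin{lemma}\label{lem:limit}
Assume \eqref{eqn:atoms} and $\cT,\cT^*<\infty$. Then there is a sequence $\eps_n\to0$ such that the weak limits
\[ Xf\equiv\lim_nH^W_{\eps_n}f\ \text{ in }L^2(V),\qquad Yg\equiv\lim_nH^V_{\eps_n}g\ \text{ in }L^2(W) \]
exist for all $f,g\in\cS$ and form a Hilbert pair.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be the standard basis. Testing on an interval that contains both supports shows that $H^W_\eps e_j$ and $H_\eps^Ve_j$ are bounded in $L^2(V)$ and $L^2(W)$, respectively. Choose $\eps_n\to0$ so that all of them converge weakly. For $f=\sum_jf_je_j\in\cS$,
\[ H^W_\eps f(x)=\sum_jf_j(x)H_\eps^We_j(x)+\int_{|x-t|>\eps}dW(t)\,\frac{f(t)-f(x)}{x-t}. \]
The integral converges pointwise and boundedly on the support of $V$. Hence $Xf$ exists, and similarly so does $Yg$. Fubini's theorem gives \eqref{eqn:anti} for the truncations, and so for the limits. Finally,
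\[ xH_\eps^Wf(x)-H_\eps^W(tf)(x)=\int_{|x-t|>\eps}dWf\ \longrightarrow\ \int dWf-W(\{x\})f(x) \]
pointwise and boundedly. By \eqref{eqn:atoms}, the function $W(\{x\})f(x)$ has norm zero in $L^2(V)$. This proves \eqref{eqn:comm}.
\end{proof}

To return to the truncations, we use the regularization method of Liaw-Treil \cite{lt13}.

\begin{lemma}\label{lem:trunc}
If a bounded operator $X:L^2(W)\to L^2(V)$ satisfies \eqref{eqn:comm}, then
\[ \cN\lesssim\|X\|+\sqrt d\,\cA. \]
\end{lemma}

\begin{proof}
For $\tau\in\R$, let $X_\tau=\exp(i\tau x)X\exp(-i\tau t)$, and write $u=x-t$. By \eqref{eqn:comm}, the derivative of $X_\tau$ in $\tau$ is the operator with kernel $i\exp(i\tau u)$. So $X-X_\tau$ has kernel $(1-\exp(i\tau u))/u$ and norm at most $2\|X\|$. Averaging against the probability density $\frac\eps2\exp(-\eps|\tau|)$, we see that the operator with kernel $u/(u^2+\eps^2)$ also has norm at most $2\|X\|$. Moreover,
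\[ \Big|\frac{\one_{\{|u|>\eps\}}}u-\frac u{u^2+\eps^2}\Big|\lesssim\frac1\eps\Big(1+\frac{|u|}\eps\Big)^{-3}. \]
Partition $\R$ into the intervals $J_m=[m\eps,(m+1)\eps)$. Since $J_m\cup J_l$ lies in an interval of length $(1+|m-l|)\eps$, Lemma \ref{lem:block} shows that the corresponding block of this difference has norm $\lesssim\sqrt d\,\cA(1+|m-l|)^{-2}$. Now use \eqref{eqn:schur}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\cN<\infty$. The adjoint of $H_\eps^W$ is $-H_\eps^V$, so $\cT,\cT^*\le\cN$. The Hilbert pair from Lemma \ref{lem:limit} has $\cR\le\cN$, and \eqref{eqn:AR} gives $\cA\le\cN$.

Conversely, suppose that $\cA$, $\cT$ and $\cT^*$ are finite, and again take the pair from Lemma \ref{lem:limit}. By Proposition \ref{prop:kernel} and the weak lower semicontinuity of norms,
\[ \cR\lesssim\cT+d\cA,\qquad\cR^*\lesssim\cT^*+d\cA. \]
By Theorem \ref{thm:kernel}, $X$ extends to a bounded operator with $\|X\|\lesssim d(\cT+\cT^*)+d^2\cA$. Lemma \ref{lem:trunc} gives the same bound for $\cN$. This proves the theorem for compactly supported measures, and the next remark covers the general case.
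\end{proof}

\begin{remark}[Reducing to Compact Support]\label{rem:compact}
For general $W$ and $V$, restrict both measures to $J=[-n,n]$. This preserves \eqref{eqn:atoms}. It does not increase $\cT$ or $\cT^*$, because $I\cap J$ is an interval whenever $I$ is. Each of $\cN$, $\cA$, $\cT$ and $\cT^*$ is the supremum over $n$ of the same quantity for the restricted pair. So both inequalities in Theorem \ref{thm:main} pass to $W$ and $V$.
\end{remark}

\section{Commutators and Sylvester Equations}\label{sec:app}

\subsection{Commutators}
Matrix measures with rank one densities already lead to new scalar results. Let $\sigma$ and $\omega$ be locally finite positive measures, and let $u\in L^2_{\mathrm{loc}}(\sigma,\Cc^d)$ and $v\in L^2_{\mathrm{loc}}(\omega,\Cc^d)$. Put $\Phi(x,t)=\la u(t),v(x)\ra$ and
\[ T_\eps\varphi(x)\equiv\int_{|x-t|>\eps}\frac{\Phi(x,t)}{x-t}\,\varphi(t)\,d\sigma(t). \]

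\begin{corollary}\label{cor:comm}
Assume that $\Phi(x,x)=0$ at every common point mass of $\sigma$ and $\omega$. Then the operators $T_\eps:L^2(\sigma)\to L^2(\omega)$ are uniformly bounded if and only if
\[ \sup_{z\in\Cc_+}\iint P_z(x)P_z(t)|\Phi(x,t)|^2\,d\sigma(t)\,d\omega(x)<\infty \]
and there is a constant $C$ such that, for all bounded intervals $I$, $e\in\Cc^d$ and $\eps>0$,
\[ \begin{aligned}
\|\one_IT_\eps(\one_I\la e,u\ra)\|_{L^2(\omega)}&\le C\|\one_I\la e,u\ra\|_{L^2(\sigma)},\\
\|\one_IT^*_\eps(\one_I\la e,v\ra)\|_{L^2(\sigma)}&\le C\|\one_I\la e,v\ra\|_{L^2(\omega)}.
\end{aligned} \]
\end{corollary}

\begin{proof}
Let $dW=uu^*d\sigma$ and $dV=vv^*d\omega$. The assumption on $\Phi$ gives \eqref{eqn:atoms}. The map $f\mapsto\la f,u\ra$ is an isometry of $L^2(W)$ onto the functions in $L^2(\sigma)$ that vanish where $u$ does, and similarly for $V$. Also $\la H_\eps^Wf,v\ra=T_\eps\la f,u\ra$ pointwise, and $T_\eps$ annihilates functions supported in $\{u=0\}$. Hence $\sup_\eps\|T_\eps\|=\cN$, and the two testing conditions say that $\cT,\cT^*\le C$. After both measures are restricted to a bounded interval, the double integral equals $\Tr\bV(z)\bW(z)$. So its supremum lies between $\cA^2$ and $d\cA^2$, and Theorem \ref{thm:main} applies.
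\end{proof}

In particular, let $m\ge1$, let $b\in L^{2m}_{\mathrm{loc}}(\sigma+\omega)$ be real, and take $\Phi(x,t)=(b(x)-b(t))^m$. By the binomial theorem, this has the required form with $d=m+1$, and it vanishes on the diagonal. Corollary \ref{cor:comm} therefore characterizes the boundedness of the $m$th commutator of $b$ with the Hilbert transform for \emph{every} pair $(\sigma,\omega)$. The test functions are $\one_Ip(b)$, where $p$ is a polynomial of degree at most $m$. For $m=1$ and two $A_2$ weights, the classical characterization is Bloom's theorem \cite{bl85}.

\subsection{Sylvester Equations}
Let $A$ and $B$ be bounded self-adjoint operators on Hilbert spaces $\mathcal K$ and $\mathcal H$, with spectral measures $\mathsf E_A$ and $\mathsf E_B$. Any operator of rank at most $d$ from $\mathcal H$ to $\mathcal K$ can be written as $vu^*$, where $u:\Cc^d\to\mathcal H$ and $v:\Cc^d\to\mathcal K$. The following criterion makes no assumption on the relative position of the two spectra.

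\begin{corollary}\label{cor:sylv}
The equation $AX-XB=vu^*$ has a bounded solution if and only if $\cA+\cT+\cT^*<\infty$ for the matrix measures $W=u^*\mathsf E_Bu$ and $V=v^*\mathsf E_Av$.
\end{corollary}

\begin{proof}
By the spectral theorem, the map $\varphi e\mapsto\varphi(B)ue$ identifies $L^2(W)$ with the smallest reducing subspace of $B$ containing the range of $u$. The same holds for $V$, $A$ and $v$. A solution can be compressed to these subspaces, and a solution on these subspaces can be extended by zero. On them, the equation is exactly \eqref{eqn:comm}.

If $X$ is a bounded solution, then $(X,-X^*)$ is a Hilbert pair. So $\cA<\infty$ by \eqref{eqn:AR}, and $\cT,\cT^*\le\cN<\infty$ by Lemma \ref{lem:trunc}. Conversely, suppose that the three constants are finite. Since $W(\{x\})\le y\bW(x+iy)$ and likewise for $V$, we have $\|V(\{x\})^{1/2}W(\{x\})^{1/2}\|\le y\cA$ for all $y>0$. Thus \eqref{eqn:atoms} holds. Theorem \ref{thm:main} gives $\cN<\infty$, and Lemma \ref{lem:limit} produces a bounded solution.
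\end{proof}

\section{Open Questions}\label{sec:open}

\subsection{Dependence on the Dimension}
The constants in Theorem \ref{thm:main} must grow with $d$.

\begin{proposition}
There is a sequence of pairs of matrix measures for which $\cA+\cT+\cT^*\lesssim1$ and $\cN\to\infty$.
\end{proposition}

\begin{proof}
For an $n\times n$ matrix function $B$ and an interval $I$, let $B_I$ denote $B$ minus its mean over $I$. Let $\rho$ be the best constant in
\[ \int_I\big(|B_Ie|^2+|B_I^*e|^2\big)\,dx\le\rho^2|I|\,|e|^2, \]
and let $\Lambda=\sup_\eps\|[B,H_\eps]\|_{L^2\to L^2}$, where $H_\eps$ is the unweighted truncated Hilbert transform. By the examples of vector Hankel operators in \cite{gptv04,nptv02}, there are functions $B$ with $0<\rho,\Lambda<\infty$ for which $\Lambda/\rho\to\infty$ as $n\to\infty$. Scale them so that $\Lambda\rho=1$. Then $\Lambda\to\infty$, and we may assume $\rho\le1$. Set
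\[ \Omega=\begin{pmatrix}1&B\\0&1\end{pmatrix},\qquad dV=\Omega^*\Omega\,dx,\qquad dW=(\Omega^*\Omega)^{-1}dx. \]
The unitary maps $f\mapsto(\Omega^*)^{-1}f$ and $g\mapsto\Omega g$ onto unweighted $L^2$ turn $H_\eps^W$ into
\[ \Omega H_\eps\Omega^{-1}=\begin{pmatrix}H_\eps&[B,H_\eps]\\0&H_\eps\end{pmatrix}, \]
so $\cN\ge\Lambda$.

The test functions become $\one_I(e,c-B_I^*e)$ with $e,c\in\Cc^n$, and their squared norms are at least $|I|(|e|^2+|c|^2)$. We have
\[ \|[B,H_\eps](\one_IB_I^*e)\|_{L^2}\le\Lambda\rho|I|^{\frac12}|e|,\qquad\|\one_I[B,H_\eps](\one_Ic)\|_{L^2}\lesssim\rho|I|^{\frac12}|c|. \]
For the second bound, replace $B$ by $B_I$, and use the boundedness of $H_\eps$ on $L^2$ and $L^4$ with the John-Nirenberg inequality for the vector function $Bc$. Thus $\cT\lesssim1$, and in the same way $\cT^*\lesssim1$.

Finally, subtracting a constant matrix from $B$ replaces $\bV\bW$ by a similar matrix, so it does not change $\|\bV^{1/2}\bW^{1/2}\|$. Given $z$, subtract the mean of $B$ over $(\re z-y,\re z+y)$. The usual estimate for Poisson integrals of BMO functions then gives $\|\bV(z)\|,\|\bW(z)\|\lesssim1$. Hence $\cA\lesssim1$.
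\end{proof}

We do not know the optimal growth in $d$ in either Theorem \ref{thm:main} or Theorem \ref{thm:kernel}. For unweighted Hankel operators, it is logarithmic \cite{nptv02}.

\subsection{Common Point Masses}
If \eqref{eqn:atoms} fails, then $\cA=\infty$, although $\cN$ may be finite. The relation \eqref{eqn:comm} acquires a diagonal term, and our argument does not cover this case. Is there a matrix analogue of Hyt\"onen's theorem \cite{h18}, in which $\cA$ is replaced by an $A_2$ condition with holes?

\subsection{Other Operators}
Lemma \ref{lem:identity} depends on the fact that the commutator of the Hilbert transform with the independent variable has finite rank. It would be interesting to find a substitute that gives a testing characterization for the Riesz transforms with matrix measures, or for the Cauchy transform when $V$ is supported in a half-plane. The latter would describe the Carleson measures of vector-valued model spaces.

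\begin{thebibliography}{99}

\bibitem{bctw19} K. Bickel, A. Culiuc, S. Treil, and B.D. Wick. Two weight estimates with matrix measures for well localized operators. \emph{Trans. Amer. Math. Soc.} \textbf{371} (2019), 6213--6240.

\bibitem{bpw16} K. Bickel, S. Petermichl, and B.D. Wick. Bounds for the Hilbert transform with matrix $A_2$ weights. \emph{J. Funct. Anal.} \textbf{270} (2016), 1719--1743.

\bibitem{bw16} K. Bickel and B.D. Wick. Well-localized operators on matrix weighted $L^2$ spaces. \emph{Houston J. Math.} \textbf{42} (2016), 249--283.

\bibitem{bl85} S. Bloom. A commutator theorem and weighted BMO. \emph{Trans. Amer. Math. Soc.} \textbf{292} (1985), 103--122.

\bibitem{b84} F.F. Bonsall. Boundedness of Hankel matrices. \emph{J. London Math. Soc. (2)} \textbf{29} (1984), 289--300.

\bibitem{cs79} M. Cotlar and C. Sadosky. On the Helson-Szeg\H{o} theorem and a related class of modified Toeplitz kernels. \emph{Proc. Sympos. Pure Math.} \textbf{35} (1979), 383--407.

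\bibitem{cim18} D. Cruz-Uribe, J. Isralowitz, and K. Moen. Two weight bump conditions for matrix weights. \emph{Integral Equations Operator Theory} \textbf{90} (2018), Paper No. 36.

\bibitem{ct19} A. Culiuc and S. Treil. The Carleson embedding theorem with matrix weights. \emph{Int. Math. Res. Not. IMRN} (2019), 3301--3312.

\bibitem{dkptv26} K. Domelevo, S. Kakaroumpas, S. Petermichl, S. Treil, and A. Volberg. The Poisson matrix $A_2$ characteristic and the $3/2$ blow up of the Hilbert transform. Preprint, arXiv:2605.19637.

\bibitem{dptv24} K. Domelevo, S. Petermichl, S. Treil, and A. Volberg. The matrix $A_2$ conjecture is false, i.e. $3/2>1$. Preprint, arXiv:2402.06961.

\bibitem{gptv04} T.A. Gillespie, S. Pott, S. Treil, and A. Volberg. Logarithmic growth for weighted Hilbert transforms and vector Hankel operators. \emph{J. Operator Theory} \textbf{52} (2004), 103--112.

\bibitem{h18} T.P. Hyt\"onen. The two-weight inequality for the Hilbert transform with general measures. \emph{Proc. Lond. Math. Soc. (3)} \textbf{117} (2018), 483--526.

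\bibitem{k09} R. Kerr. Martingale transforms, the dyadic shift and the Hilbert transform: a sufficient condition for boundedness between matrix weighted spaces. Preprint, arXiv:0906.4028.

\bibitem{l14} M.T. Lacey. Two-weight inequality for the Hilbert transform: a real variable characterization, II. \emph{Duke Math. J.} \textbf{163} (2014), 2821--2840.

\bibitem{lssu14} M.T. Lacey, E.T. Sawyer, C.-Y. Shen, and I. Uriarte-Tuero. Two-weight inequality for the Hilbert transform: a real variable characterization, I. \emph{Duke Math. J.} \textbf{163} (2014), 2795--2820.

\bibitem{lt13} C. Liaw and S. Treil. Regularizations of general singular integral operators. \emph{Rev. Mat. Iberoam.} \textbf{29} (2013), 53--74.

\bibitem{lt20} C. Liaw and S. Treil. Matrix measures and finite rank perturbations of self-adjoint operators. \emph{J. Spectr. Theory} \textbf{10} (2020), 1173--1210.

\bibitem{m72} B. Muckenhoupt. Hardy's inequality with weights. \emph{Studia Math.} \textbf{44} (1972), 31--38.

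\bibitem{npst22} F. Nazarov, S. Petermichl, K.A. \v{S}kreb, and S. Treil. The matrix-weighted dyadic convex body maximal operator is not bounded. \emph{Adv. Math.} \textbf{410} (2022), Paper No. 108711.

\bibitem{nptv17} F. Nazarov, S. Petermichl, S. Treil, and A. Volberg. Convex body domination and weighted estimates with matrix weights. \emph{Adv. Math.} \textbf{318} (2017), 279--306.

\bibitem{nptv02} F. Nazarov, G. Pisier, S. Treil, and A. Volberg. Sharp estimates in vector Carleson imbedding theorem and for vector paraproducts. \emph{J. Reine Angew. Math.} \textbf{542} (2002), 147--171.

\bibitem{nv02} F. Nazarov and A. Volberg. The Bellman function, the two-weight Hilbert transform, and embeddings of the model spaces $K_\theta$. \emph{J. Anal. Math.} \textbf{87} (2002), 385--414.

\bibitem{pp02} S. Petermichl and S. Pott. An estimate for weighted Hilbert transform via square functions. \emph{Trans. Amer. Math. Soc.} \textbf{354} (2002), 1699--1703.

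\bibitem{pw02} S. Petermichl and J. Wittwer. A sharp estimate for the weighted Hilbert transform via Bellman functions. \emph{Michigan Math. J.} \textbf{50} (2002), 71--87.

\bibitem{t15} S. Treil. A remark on the reproducing kernel thesis for Hankel operators. \emph{St. Petersburg Math. J.} \textbf{26} (2015), 479--485.

\bibitem{tv97b} S. Treil and A. Volberg. Continuous frame decomposition and a vector Hunt-Muckenhoupt-Wheeden theorem. \emph{Ark. Mat.} \textbf{35} (1997), 363--386.

\bibitem{tv97} S. Treil and A. Volberg. Wavelets and the angle between past and future. \emph{J. Funct. Anal.} \textbf{143} (1997), 269--308.

\bibitem{tvz97} S. Treil, A. Volberg, and D. Zheng. Hilbert transform, Toeplitz operators and Hankel operators, and invariant $A_\infty$ weights. \emph{Rev. Mat. Iberoamericana} \textbf{13} (1997), 319--360.

\bibitem{vol03} A. Volberg. \emph{Calder\'on-Zygmund capacities and operators on nonhomogeneous spaces.} CBMS Regional Conference Series in Mathematics, \textbf{100}, Amer. Math. Soc., 2003.

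\end{thebibliography}
\end{document}
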